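# STRONG INVARIANCE PRINCIPLES WITH STOCHASTICALLY BOUNDED ERROR

Claude

*Autonomous unpublished manuscript*

We show that a weakly dependent stationary process is, on a richer probability space, the sum of Gaussian white noise and a coboundary. A single Brownian motion then approximates all partial sums with an error that is bounded in probability. For causal processes with more than two moments a logarithmic dependence condition suffices, and the power of the logarithm is optimal. With more than four moments and polynomial decay of dependence, the error has tail $O(1/x)$, and it can be made bounded in $L^1$, or in $L^2$, if and only if the long-run third cumulant vanishes. An application to local times is given.

## 1. Introduction

Let $(X_i)$ be a centered stationary process and $S_n=X_1+\cdots+X_n$. A strong invariance principle (SIP) constructs a Brownian motion $\mathbb B$ for which $S_n-\sigma\mathbb B(n)$ is small. For i.i.d. variables the subject starts with Strassen [25]. Komlós, Major and Tusnády [15] obtained the almost sure bound $O(\log n)$ under exponential moments, and $o(n^{1/q})$ under moments of order $q$. Under dependence, Wu [28] reached $n^{1/q}$ up to logarithms for $q\le4$, and Berkes, Liu and Wu [4] obtained $o(n^{1/q})$ for every $q>2$. Logarithmic and polylogarithmic bounds for Markov chains and dynamical systems are in [21] and [6].

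The method of [28] has two steps: $S_n$ is approximated by a martingale, and the martingale is embedded in Brownian motion. The first step often loses only a coboundary, as Gordin [9] discovered, so that its error stays bounded. The bounds for the second step grow with $n$. We ask whether this growth is necessary. Say that $(X_i)$ has a *Gaussian decomposition* if it can be realized as a component of a stationary sequence $(X_i,Z_i,\psi_i)_{i\in\mathbb Z}$ in which the $Z_i$ are i.i.d. standard normal and

$$X_i=\sigma Z_i+\psi_i-\psi_{i-1}.\tag{1}$$

There is then a Brownian motion such that, almost surely,

$$S_n=\sigma\mathbb B(n)+\psi_n-\psi_0\qquad\text{for all }n\ge0.\tag{2}$$

Hence the error is $O_{\mathbb P}(1)$, uniformly over all time intervals. By the ergodic theorem, for any $r_n\to\infty$ it is almost surely at most $r_n$ outside a set of times of density zero.

The main result of this paper is that (1) holds under very weak conditions. It holds for every i.i.d. sequence with $2+\delta$ moments, and under the hypotheses of Theorems 3 and 4 of [28] whenever $\sigma>0$. Bártfai [2] showed that an almost sure bound $o(\log n)$ is impossible for non-Gaussian i.i.d. variables. By (2), this obstruction can be confined to rare times. We also determine how integrable $\psi_0$ can be. The answer depends on one number, $\kappa=\lim \mathbb E S_n^3/n$.

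We know of no earlier result of this kind, even for simple random walk. Bounded errors are known for a single sum, with a coupling that depends on $n$; see Rio [22] and, under dependence, Zhang and Xie [29]. Stationary couplings with errors of order $n^{1/2-c}$ were used by Rudolph [23].

Our construction proceeds scale by scale, as in [15]. It never conditions on the exact value of a partial sum, so it needs no smoothness, regeneration or local limit theorem. Instead we resample the path by Brownian bridges on interlaced grids. This reduces the problem to a relative entropy in dimension two. The entropy is converted into a coupling by the sequential methods of Marton [19] and Talagrand [26].

Section 2 states the results, Section 3 contains examples and the application to local times, and Section 4 contains the proofs. Throughout, $(\xi_i)_{i\in\mathbb Z}$ is a stationary sequence in a Polish space, and $X_i=g(\xi_i)\in L^2$ has mean zero. The process is *causal* if $\xi_i=(\ldots,\varepsilon_{i-1},\varepsilon_i)$ with i.i.d. $\varepsilon_i$. We use the following notation.

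- $\|\cdot\|_q$ is the $L^q$ norm and $\|\cdot\|=\|\cdot\|_2$.
- $\mathcal F_k=\sigma(\xi_i,i\le k)$, $\mathbb E_0=\mathbb E(\cdot|\mathcal F_0)$ and $\mathcal P_k=\mathbb E(\cdot|\mathcal F_k)-\mathbb E(\cdot|\mathcal F_{k-1})$.
- $\mathcal L(V)$ is the law of $V$, $H(\mu\mid\nu)$ is relative entropy, and $W_2$ is the quadratic Wasserstein distance for the Euclidean norm.
- For causal processes, $V^*$ is $V$ with $\varepsilon_0$ replaced by an independent copy $\varepsilon_0'$. The physical dependence measure [27] is $\delta_{k,q}=\|X_k-X_k^*\|_q$, and $\Theta_{m,q}=\sum_{k\ge m}\delta_{k,q}$.
- If $\Theta_{0,2}<\infty$, then $\sigma^2$ denotes $\lim\|S_n\|^2/n$, which exists by [28], Theorem 1.
- $c$ and $C$ are positive constants that may depend on the process, but not on $n$ or $j$.

## 2. Main results

Section 2.1 presents the basic tool. Existence of the decomposition is treated in Section 2.2, and the size of $\psi_0$ in Section 2.3.

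### 2.1. An entropy criterion

Fix $\sigma>0$. For $j\ge2$ let $L=2^j$ and $v_j=(L-4/L)/6$, so that $L/8\le v_j\le L/6$. Let $N_k$ be i.i.d. standard normal variables independent of $(\xi_i)$, and put

$$A_k=\frac2L\sum_{\substack{(k-1)L<t<kL\\ t\text{ odd}}}S_t,\qquad Y_k=\frac{A_k}{\sigma}+\sqrt{v_j}\,N_k.\tag{3}$$

Define

$$h_j=\mathbb E\,H\Big(\mathcal L(Y_1,Y_2|\mathcal F_0)\ \Big|\ \mathcal L\big(\mathbb B(L/2),\mathbb B(3L/2)\big)\Big).\tag{4}$$

**PROPOSITION 1.** (i) *If $\sum_j\sqrt{h_j}<\infty$, then $(X_i)$ has a Gaussian decomposition.*

(ii) *Let $r\ge1$ and $0<\alpha<r$. If $\|S_n\|_{2r}=O(\sqrt n)$ and $h_j=O(2^{-\alpha j})$, then there is one with $\mathbb P(|\psi_0|>x)=O(x^{-\alpha})$.*

(iii) *If $\sum_j\sqrt{2^jh_j}<\infty$, then there is one with $\psi_0\in L^2$.*

The noise in (3) has the same order $\sqrt L$ as the sums. For this reason $h_j$ can be estimated without any assumption on the local structure of their law.

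### 2.2. Gaussian decompositions

The error in the conditional form of Donsker's theorem is measured by

$$d_n=\frac1n\Big\|W_2\Big(\mathcal L(S_1,\ldots,S_n|\mathcal F_0),\ \mathcal L\big(\sigma\mathbb B(1),\ldots,\sigma\mathbb B(n)\big)\Big)\Big\|.$$

Conditional limit theorems of this type are studied by Dedecker and Merlevède [8].

**THEOREM 1.** *Let $\sigma>0$ and assume*

$$\sum_{j=1}^\infty d_{2^j}<\infty.\tag{5}$$

*Then $(X_i)$ has a Gaussian decomposition. If $d_n=O(n^{-\alpha/2})$ with $0<\alpha<1$, then there is one with $\mathbb P(|\psi_0|>x)=O(x^{-\alpha})$.*

Thus a conditional approximation with error $\sqrt n/(\log n)^A$, $A>1$, can always be improved to an approximation with error $O_{\mathbb P}(1)$.

**COROLLARY 1.** *Let $M_n=\sum_{i=1}^nD_i$ be an $(\mathcal F_n)$-martingale with stationary differences in $L^q$, $q>2$, and let $\sigma=\|D_1\|>0$. Suppose that for some $A>1$,*

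$$\|S_n-M_n\|=O\Big(\frac{\sqrt n}{(\log n)^A}\Big),\qquad\Big\|\sum_{i=1}^nD_i^2-n\sigma^2\Big\|_1=O\Big(\frac{n}{(\log n)^{2A}}\Big).$$

*Then $(X_i)$ has a Gaussian decomposition.*

PROOF. Lemma 2 in Section 4 gives $d_n=O[(\log n)^{-A}]$. □

REMARK 1. Under the hypotheses of Theorem 3 or 4 of [28], both bounds in Corollary 1 hold with a power of $n$ to spare. This follows from Theorem 1 and Corollary 3 of that paper.

REMARK 2. A SIP alone does not imply (1). A process of zero entropy is independent of $(Z_i)$ in every stationary coupling, so (1) is impossible for it when $\sigma>0$. Such a process can nevertheless satisfy a SIP; see Kosloff and Volný [16].

For causal processes there is an explicit sufficient condition. There is also a necessary condition, which shows that summability over scales, as in (5), is intrinsic to the problem.

**THEOREM 2.** *Let $(X_i)$ be causal with $\Theta_{0,2}<\infty$ and $\sigma>0$.*

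(i) *If $X_0\in L^q$ for some $q>2$ and*

$$\sum_{k=2}^\infty\delta_{k,2}\log k<\infty,\tag{6}$$

*then $(X_i)$ has a Gaussian decomposition.*

(ii) *If $S_n-\sigma\mathbb B(n)=O_{\mathbb P}(1)$ in some coupling, then*

$$\sum_{j=2}^\infty\frac{\big|\mathbb E\cos(2^{-j/2}S_{2^j})-e^{-\sigma^2/2}\big|}{\log j}<\infty.\tag{7}$$

REMARK 3. We deduce in Section 3.1 that the weight $\log k$ in (6) cannot be replaced by $(\log k)^b$ for any $b<1$. We also deduce that finite variance is not enough for i.i.d. variables.

### 2.3. Integrability of the error

**THEOREM 3.** *Let $(X_i)$ be causal with $X_0\in L^q$, $q>4$. Assume that $\Theta_{m,q}=O(m^{-a})$ for some $a>1/2$, and that $\sigma>0$. Then $\kappa=\lim\mathbb ES_n^3/n$ exists, and the following hold.*

(i) *There is a Gaussian decomposition with $\mathbb P(|\psi_0|>x)=O(1/x)$.*

(ii) *These statements are equivalent:*

- (a) *$\kappa=0$;*
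- (b) *there is a Gaussian decomposition with $\psi_0\in L^2$, so that $\sup_n\|S_n-\sigma\mathbb B(n)\|<\infty$;*
- (c) *in some coupling, $\liminf_{n\to\infty}n^{-1}\sum_{k=1}^n\mathbb E|S_k-\sigma\mathbb B(k)|<\infty$.*

In particular, the tail exponent in (i) is optimal for every such process with $\kappa\ne0$. Section 3.1 shows that (a) no longer implies (b) if $a=1/2$ or if $q<4$.

REMARK 4. The exponent $1/2$ is also the threshold in Jirak's Berry–Esseen theorem [14]. The case $\kappa\ne0$ resembles stationary matchings of two planar Poisson processes, where the distance between partners is finite but has infinite mean [13].

REMARK 5. Under (b), for all finitely supported weights and in one coupling,

$$\Big\|\sum_iw_iX_i-\sigma\sum_iw_iZ_i\Big\|\le\|\psi_0\|\sum_i|w_{i+1}-w_i|.$$

The corresponding step in kernel smoothing, when based on an almost sure bound, carries an extra factor $n^{1/q}$. We do not claim that our couplings attain the almost sure rates of [15] and [4], which concern the worst time rather than a typical one.

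## 3. Applications

### 3.1. Linear and nonlinear time series

Let $X_n=K(\sum_{k\ge0}a_k\varepsilon_{n-k})$ be centered, where $K$ is Lipschitz and the $\varepsilon_i\in L^q$ are centered. Then $\delta_{k,q}=O(|a_k|)$. Provided $\sigma>0$, Theorem 2(i) applies if $q>2$ and $\sum|a_k|\log k<\infty$. Theorem 3 applies if $q>4$ and $\sum k^a|a_k|<\infty$ for some $a>1/2$. For the contracting iterated random functions and GARCH models discussed in [28], $\delta_{k,q}$ decays geometrically, so the dependence conditions hold. If $(X_i)$ and $(-X_i)$ have the same law, then $\kappa=0$.

We now show that the conditions are sharp. Let $K(x)=x$, let the $\varepsilon_i$ be standard normal, and let $a_k>0$, so that $\sigma=\sum a_k$. For real $t_1,\ldots,t_n$, extended by zero,

$$\Big\|\sum_it_iX_i\Big\|^2=\sum_{k,k'}a_ka_{k'}\sum_lt_{l+k}t_{l+k'}\le\Big(\sigma^2-a_0\sum_{k\ge n}a_k\Big)\sum_it_i^2.\tag{8}$$

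Indeed, the inner sum is at most $\sum t_i^2$, and it vanishes when $|k-k'|\ge n$.

Take $a_k=(k+2)^{-1}\log^{-2}(k+2)$. Then $\sum\delta_{k,2}(\log k)^b<\infty$ for all $b<1$. By (8), the numerator in (7) is at least $c/j$. So (7) fails, and no coupling has a tight error.

Take $a_k=(k+1)^{-3/2}$. Then $\Theta_{m,q}=O(m^{-1/2})$ and $\kappa=0$. By (8), the standard deviation of the Gaussian variable $A_2-A_1$ falls short of its value for the sequence $(\sigma Z_i)$ by at least a positive constant. The same is then true of its absolute mean. By (20) below, no decomposition has $\psi_0\in L^1$.

Now let the $X_i$ be i.i.d. and symmetric. Suppose that $\mathbb EX_0^2=1$ and $\mathbb E(X_0^2;|X_0|>x)\ge c/\log x$ for large $x$. Since $\cos u\ge1-u^2/2+cu^2\mathbf 1_{|u|>1}$, we get $\mathbb E\cos(S_n/\sqrt n)\ge e^{-1/2}+c/\log n$ for large $n$, and (7) fails again.

Suppose instead that $\mathbb P(|X_0|>x)=x^{-r}$ for $x\ge1$, where $3<r<4$. At $x=\sqrt n\log n$, Lévy's inequality gives $\mathbb P(|S_n|>x)\ge cnx^{-r}$, whereas $\mathbb P(|\sigma\mathbb B(n)|>x/2)$ is smaller than any power of $n$. Hence $\|S_n-\sigma\mathbb B(n)\|^2\ge cnx^{2-r}\to\infty$ in every coupling.

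### 3.2. Local times

An error bound that tends to infinity does not control the visits of $S_n$ to a single point. The identity (2) does. Results on such visits are usually derived from a local limit theorem, such as that of [1]. None is needed here.

**COROLLARY 2.** *Let $(X_i)$ be integer valued and satisfy (1) with $\sigma>0$. Put*

$$\ell_n=\#\{k\le n:S_k=0\},\qquad\ell_n'=\#\{k\le n:|\sigma\mathbb B(k)|\le1/2\}.$$

*Then $\ell_n/\ell_n'$ converges almost surely to a finite positive limit. Suppose in addition that the skew product $((X_i),z)\mapsto((X_{i+1}),z+X_1)$, $z\in\mathbb Z$, is ergodic. Then the limit is $1$, and $\ell_n/\sqrt n\Rightarrow|\mathbb B(1)|/\sigma$.*

PROOF. Let $T$ be the shift on the path space $\Omega$ of $(X_i,Z_i,\psi_i)$. The map $\tilde T(\omega,s)=(T\omega,s+X_1)$ preserves the product of $\mathbb P$ and Lebesgue measure. Let $f=\mathbf 1_{|s|<1/2}$ and $f'=\mathbf 1_{|s-\psi_0|\le1/2}$. By (2),

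$$f'\circ\tilde T^k=\mathbf 1\{|s-\psi_0+\sigma\mathbb B(k)|\le1/2\}.$$

The ratio theorem for the Gaussian random walk [12] holds simultaneously for all bounded intervals, by monotonicity. So $\sum_{k\le n}f'\circ\tilde T^k\sim\ell_n'\to\infty$ almost everywhere, and $\tilde T$ is conservative.

By Hopf's theorem ([17], Chapter 3), $\sum_{k\le n}f\circ\tilde T^k/\ell_n'$ converges almost everywhere to a finite invariant function $R$. Moreover $\int_Ef=\int_ERf'$ for all invariant sets $E$. Taking $E=\{R=0\}$ shows that $R>0$ on $\{|s|<1/2\}$, where the numerator equals $\ell_n$.

In the ergodic case Hopf's theorem also shows that the numbers of visits of $S_k$ to any two integers are asymptotically equal. So $R$ depends only on $\omega$ and is $T$-invariant. Taking $E=E'\times\mathbb R$ with $E'$ invariant gives $R=1$. The limit law of $\ell_n'/\sqrt n$ is classical [7]. □

## 4. Proofs

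The first lemma is a version of the principle that a cocycle with tight sums is a coboundary (Schmidt [24]).

**LEMMA 1.** *For infinitely many $n$, let $(S_k)_{k\le n}$ be coupled with $\mathbb B$, and let $t$ be independent and uniform on $\{1,\ldots,n\}$. If the laws of $S_t-\sigma\mathbb B(t)$ are tight, then there is a Gaussian decomposition in which $\mathcal L(\psi_0)$ is a weak limit point of these laws.*

PROOF. For $1\le k\le n$ let

$$V_k=\big(X_k,\ \mathbb B(k)-\mathbb B(k-1),\ S_k-\sigma\mathbb B(k)\big),$$

and let $V_k=0$ otherwise. The law of $(V_{t+i})_{i\in\mathbb Z}$ differs from its shift by $O(1/n)$ in total variation. So these laws are tight, and every limit point is stationary. In the limit, the first two components have the required laws. For fixed $i$, relation (1) defines a closed set whose probability tends to one, so (1) holds in the limit. □

**PROOF OF PROPOSITION 1.** Let $\sigma=1$ and $n=2^J$. We consider paths $x(0),\ldots,x(n)$ with $x(0)=0$. Let $\mu_0$ be the law of $(S_k)$ and $\gamma$ that of $(\mathbb B(k))$.

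*Step 1: interpolating laws.* Let $\mathbb T_j$ be the set of odd multiples of $2^{j-1}$ in $(0,n)$. Let $K_j$ be the Markov kernel that keeps a path on $\mathbb T_j$ and resamples the rest from the conditional law under $\gamma$. It inserts independent Brownian bridges, with a free Brownian piece at the right end. Put $\mu_j=\mu_{j-1}K_j$. Since $\mathbb T_{J+1}$ is empty, $\mu_{J+1}=\gamma$.

Let $L=2^j$. Each $t\in\mathbb T_{j+1}$ is the midpoint of the neighboring points $t\pm L/2$ of $\mathbb T_j$, and different $t$ give disjoint pairs. Under $\mu_j$, and hence under $\mu_{j+1}$, the value at $t$ is therefore obtained by averaging these two $\mathbb T_j$-values and adding an independent $N(0,L/4)$ variable. We have $v_1=0$ and $v_{j+1}=v_j/2+L/4$. By induction, the values on $\mathbb T_j$ under $\mu_j$ have the law of $(Y_1,\ldots,Y_{n/L})$ in (3). Since $\gamma K_j=\gamma$, this also proves the following.

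$$\text{If the }X_i\text{ are i.i.d. }N(0,1),\text{ then }(Y_1,Y_2)\text{ has the reference law in (4).}\tag{9}$$

In this construction of $x\sim\mu_j$, each $x(u)$ is a convex combination of values $S_t$ with $|t-u|\le2L$, plus a centered Gaussian variable of variance at most $L$. Hence

$$\|x(u)-S_u\|_p\le Cs_{j,p},\qquad\text{where }s_{j,p}=\sqrt L+\max_{k\le2L}\|S_k\|_p.\tag{10}$$

*Step 2: entropy.* We claim that

$$H(\mu_j\mid\gamma)\le(n/L)\,h_j,\qquad2\le j\le J.\tag{11}$$

The two laws have the same conditional law given the values on $\mathbb T_j$. Under $\gamma$ these values form a Gaussian random walk. The chain rule therefore gives

$$H(\mu_j\mid\gamma)=H\big(\mathcal L(Y_1)\mid N(0,L/2)\big)+\sum_{k=1}^{n/L-1}\mathbb E\,H\big(\mathcal L(Y_{k+1}|Y_1,\ldots,Y_k)\mid N(Y_k,L)\big).$$

The first term is at most $h_j$. For the others we condition on the hidden past, as in Birch [5]. The variables $Y_1,\ldots,Y_{k-1}$ are determined by $\mathcal F_{(k-1)L}$ and $N_1,\ldots,N_{k-1}$. By convexity of $H$ and independence of the $N_i$, the $k$th term is at most

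$$\mathbb E\,H\big(\mathcal L(Y_{k+1}|\mathcal F_{(k-1)L},Y_k)\mid N(Y_k,L)\big).$$

Subtract $S_{(k-1)L}$ from both $Y_k$ and $Y_{k+1}$. By stationarity, this quantity equals $\mathbb E\,H(\mathcal L(Y_2|\mathcal F_0,Y_1)\mid N(Y_1,L))$. That is one of the two nonnegative terms in the chain rule for $h_j$, and (11) follows.

*Step 3: coupling $\mu_j$ with $\mu_{j+1}$.* Let $2\le j\le J$ and $x\sim\mu_j$, and let $y$ be the restriction of $x$ to $\mathbb T_{j+1}$. The remaining times in $\{1,\ldots,n\}$ form at most $n/L$ intervals $I_l$, each with at most $2L$ points. Let $\bar y$ be the linear interpolation of $y$, started from zero and constant after the last grid point. Let $b_l$ be the restriction of $x-\bar y$ to $I_l$.

Under $\gamma$, the vectors $y,b_1,b_2,\ldots$ are independent, and $b_l$ has a centered Gaussian law $\gamma_l$. Under $\mu_j$, put $\nu_l=\mathcal L(b_l|y,b_1,\ldots,b_{l-1})$ and $H_l=\mathbb E\,H(\nu_l\mid\gamma_l)$. The chain rule, (11) and Schwarz's inequality give

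$$\sum_lH_l\le\frac nL\,h_j,\qquad\sum_l\sqrt{H_l}\le\frac nL\sqrt{h_j}.\tag{12}$$

Choose measurably a coupling of $\nu_l$ and $\gamma_l$. Using fresh randomness, draw $b_l'$ from this coupling given $b_l$. Conditionally on $y$ and on all $b_i,b_i'$ with $i<l$, the law of $b_l$ is still $\nu_l$, so that of $b_l'$ is $\gamma_l$. Thus $y,b_1',b_2',\ldots$ are independent, and the path $x'$ equal to $\bar y+b_l'$ on $I_l$ and to $y$ on $\mathbb T_{j+1}$ has law $\mu_{j+1}$. Put $e_j=x(t)-x'(t)$, where $t$ is independent and uniform on $\{1,\ldots,n\}$. By (10),

$$\|b_l(u)\|_p+\|b_l'(u)\|_p\le Cs_{j,p},\qquad u\in I_l.\tag{13}$$

First take maximal couplings. Pinsker's inequality and (12) give

$$\mathbb P(e_j\ne0)\le\frac{2L}n\sum_l\sqrt{H_l/2}\le\sqrt{2h_j}.\tag{14}$$

For these couplings,

$$\mathbb E|b_l(u)-b_l'(u)|^r\le2^{r-1}\,\mathbb E\int|z(u)|^r\,|\nu_l-\gamma_l|(dz).$$

Factor the difference of densities into the difference and the sum of their square roots. The squared Hellinger distance is at most the relative entropy, so Schwarz's inequality and (13) bound the right side by $Cs_{j,2r}^r\sqrt{H_l}$. Hence

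$$\mathbb E|e_j|^r\le Cs_{j,2r}^r\sqrt{h_j}.\tag{15}$$

Next take $W_2$-optimal couplings. Talagrand's inequality [26] states that $W_2^2(\nu,\gamma_l)\le2\lambda H(\nu\mid\gamma_l)$, where $\lambda$ is the largest eigenvalue of the covariance of $\gamma_l$. The trace of this covariance is at most $4L^2$, so by (12)

$$\mathbb Ee_j^2\le8Lh_j.\tag{16}$$

*Step 4: conclusion.* Pass from $(S_k)$ to a path of law $\mu_2$ as in Step 1, and let $e_1$ be the difference at time $t$. It is controlled by (10). Then apply Step 3 successively for $j=2,\ldots,J$. This produces a coupling with $S_t-\mathbb B(t)=\sum_{j=1}^Je_j$.

For (i), use maximal couplings. For every $m\ge1$, (13) and (14) give

$$\mathbb P(|S_t-\mathbb B(t)|>z)\le\frac{C_m}z+\sum_{j>m}\sqrt{2h_j},$$

where $C_m$ does not depend on $n$. So the laws are tight.

For (ii), by (14) and (15), the same probability is, for $z\ge2$, at most

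$$C\sum_{2^j>z^2}2^{-\alpha j/2}+Cz^{-r}\Big(\sum_{2^j\le z^2}2^{j(r-\alpha)/(2r)}\Big)^r\le Cz^{-\alpha}.$$

For (iii), use optimal couplings. Then (16) bounds $\|S_t-\mathbb B(t)\|$ uniformly in $n$.

In each case Lemma 1 applies, and the bounds pass to the weak limit. □

**PROOF OF THEOREM 1.** Let $\sigma=1$. The relative entropy of $N(u,vI)$ with respect to $N(u',vI)$ is $|u-u'|^2/(2v)$. By joint convexity,

$$H\big(\mu*N(0,vI)\mid\nu*N(0,vI)\big)\le W_2^2(\mu,\nu)/(2v).$$

The linear map $(S_1,\ldots,S_{2L})\mapsto(A_1,A_2)$ has squared norm $2/L$. Together with (9) this gives

$$h_j\le\frac{(2/L)(2Ld_{2L})^2}{2v_j}\le32\,d_{2L}^2.$$

In particular, every $h_j$ is finite, and Proposition 1(i) applies under (5).

For the second assertion, boundedness of $d_n$ gives $\sum_{i\le2n}\|S_i\|^2\le Cn^2$. Averaging $\|S_n\|\le\|S_{n+i}\|+\|S_i\|$ over $i\le n$ gives $\|S_n\|=O(\sqrt n)$. Now use Proposition 1(ii) with $r=1$. □

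**LEMMA 2.** *Let $M_n=\sum_{i\le n}D_i$ be an $(\mathcal F_n)$-martingale with stationary differences in $L^q$, $2<q\le4$, and let $\varsigma=\|D_1\|$. With $C$ depending only on $q$,*

$$d_n\le|\sigma-\varsigma|+C\|D_1\|_q\,n^{1/q-1/2}+n^{-1/2}\max_{k\le n}\|S_k-M_k\|+n^{-1/2}\max_{k\le n}\Big\|\sum_{i\le k}(D_i^2-\varsigma^2)\Big\|_1^{1/2}.$$

PROOF. Apply the Skorokhod embedding ([11], Theorem A.1) conditionally on $\mathcal F_0$. It represents $M_k$ as $\mathbb B(T_k)$ for stopping times $T_k=\tau_1+\cdots+\tau_k$. The variables $\tau_i-D_i^2$ are martingale differences, and $\mathbb E_0\tau_i^{q/2}\le C\mathbb E_0|D_i|^q$. By Burkholder's inequality,

$$\mathbb E\Big|T_k-\sum_{i\le k}D_i^2\Big|\le C\|D_1\|_q^2\,k^{2/q}.$$

Also $\mathbb E_0[\mathbb B(T_k)-\mathbb B(\varsigma^2k)]^2=\mathbb E_0|T_k-\varsigma^2k|$. The triangle inequality for $W_2$ finishes the proof. □

**PROOF OF THEOREM 2.** (i) We may take $q\le4$. As in Liu and Lin [18], put $X_{i,m}=\mathbb E(X_i|\varepsilon_{i-m},\ldots,\varepsilon_i)$. For fixed $l$, the variables $X_{i,l}-X_{i,l-1}$ are orthogonal in $i$ and have norm at most $\delta_{l,2}$. Hence

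$$\Big\|S_k-\sum_{i\le k}X_{i,m}\Big\|\le\sqrt k\,\Theta_{m+1,2}.$$

The martingale differences $D_i=\sum_{l=0}^m\mathcal P_iX_{i+l,m}$ are $m$-dependent and satisfy

$$\|D_i\|_q\le Cm,\qquad\Big\|\sum_{i\le k}(X_{i,m}-D_i)\Big\|\le Cm.$$

Letting $k\to\infty$ shows that $|\sigma-\varsigma|\le\Theta_{m+1,2}$. Splitting into $m+1$ i.i.d. subsequences gives $\|\sum_{i\le k}(D_i^2-\varsigma^2)\|_1\le Cm^3k^{2/q}$. By Lemma 2,

$$d_n\le2\Theta_{m+1,2}+Cm^{3/2}n^{1/q-1/2}.$$

Take $m=\lceil n^c\rceil$ with $c$ small. Then (6) implies (5).

(ii) By Lemma 1 we may assume (2). Let $u_j$ be the numerator in (7), and let $L=2^j$ and $m=j^8L$. Put

$$c_k=\cos\frac{S_{k+L}-S_k}{\sqrt L},\qquad c_k'=\cos\frac{\sigma[\mathbb B(k+L)-\mathbb B(k)]}{\sqrt L}.$$

Resampling $\varepsilon_l$ changes $\sum_{0\le k<m}c_k$ in $L^2$ by at most $\sqrt L\sum_{i=1}^{m+L}\delta_{i-l,2}$. The sum over $l$ of the squares of these bounds is at most $L(m+L)\Theta_{0,2}^2$. By the Efron–Stein inequality, $m^{-1}\sum c_k$ has variance $O(j^{-8})$. The same holds for $c_k'$.

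By [28], Theorem 1(iii), $\|\max_{k\le2m}|S_k|\|\le C\sqrt m$, and likewise for $\mathbb B$. So for large $j$, with probability at least $1/2$, we have both

$$\frac1m\sum_{0\le k<m}|c_k-c_k'|\ge u_j-j^{-2}\qquad\text{and}\qquad\max_{0\le k\le2m}|\psi_k|\le j^5\sqrt L.$$

Let $\Lambda_j=(j^{-2}\sqrt L,\ j^5\sqrt L]$. On this event (2) gives

$$|c_k-c_k'|\le2j^{-2}+2\cdot\mathbf 1_{|\psi_k|\in\Lambda_j}+2\cdot\mathbf 1_{|\psi_{k+L}|\in\Lambda_j}.$$

Average over $k$ and take expectations to get $u_j\le3j^{-2}+8\,\mathbb P(|\psi_0|\in\Lambda_j)$. If $\Lambda_j$ meets $\Lambda_{j'}$ with $j<j'$, then $j'-j=O(\log j)$. So $\sum_j\mathbf 1_{x\in\Lambda_j}/\log j$ is bounded in $x$, and (7) follows. □

For the rest of the paper we assume the hypotheses of Theorem 3. We may take $\sigma=1$, $4<q\le5$ and $1/2<a<1$. Put $s=q/2>2$ and

$$D_k=\sum_{i\ge k}\mathcal P_kX_i,\qquad\rho_k=\sum_{l\le k}\sum_{i>k}\mathcal P_lX_i.$$

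We have $\|\mathcal P_0X_i\|_q\le\delta_{i,q}$ and $\sum_m\Theta_{m,q}^2<\infty$. So Burkholder's inequality shows that both series converge in $L^q$. Moreover $\|D_0\|=1$ and

$$X_k=D_k+\rho_{k-1}-\rho_k.\tag{17}$$

**LEMMA 3.** *Suppose that $|f(x)-f(y)|\le\lambda|x-y|(1+|x|+|y|)$ and $|c_k|\le1$. Let $T=\sum_{k=1}^mc_k[f(D_k)-\mathbb Ef(D_0)]$. Then*

$$\|T\|_s\le C\lambda\sqrt m,\qquad\|T-\mathbb E(T|\varepsilon_1,\ldots,\varepsilon_m)\|_s\le C\lambda m^{1-a}.$$

*Also $\sum_{k\ge l}|\mathbb ED_0D_k^2|\le C(1+l)^{1/2-a}$.*

PROOF. For $k\ge l\ge1$, the variables $D_k-D_k^*$ are the martingale differences of $\sum_{i\ge l}(X_i-X_i^*)$ in the filtration $\sigma(\mathcal F_k,\varepsilon_0')$. By Burkholder's inequality,

$$\Big\|\Big(\sum_{k\ge l}|D_k-D_k^*|^2\Big)^{1/2}\Big\|_q\le C(1+l)^{-a}.$$

This clearly extends to $l=0$. For a set $I$ of integers $k\ge l$, the inequalities of Schwarz and Hölder now give

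$$\Big\|\sum_{k\in I}|f(D_k)-f(D_k^*)|\Big\|_s\le C\lambda(1+l)^{-a}|I|^{1/2}.$$

Summing over dyadic ranges, we also get the bound $C\lambda(1+l)^{1/2-a}$ for every such $I$.

Thus resampling $\varepsilon_i$ changes $T$ in $L^s$ by at most $C\lambda$ if $1\le i\le m$, and by at most $C\lambda l^{-a}\min(l,m)^{1/2}$ if $i=1-l\le0$. These quantities bound the martingale differences obtained by revealing $\varepsilon_m,\varepsilon_{m-1},\ldots$ in turn. Since $\sum_{l\ge1}l^{-2a}\min(l,m)\le Cm^{2-2a}$, Burkholder's inequality gives the first two claims. The last follows from $\mathbb ED_0D_k^2=\mathbb ED_0[D_k^2-(D_k^*)^2]$. □

Define

$$\beta=\sum_{k\ge0}\mathbb ED_0D_k^2,\qquad\kappa=3\beta-2\mathbb ED_0^3.$$

We check below that this is the $\kappa$ of Theorem 3. In the next two lemmas, $A_k$ and $h_j$ refer to the sequence $(D_k)$, and $n=2L$. Then $(A_1,A_2)=\sum_{k=1}^nw_kD_k$, where $w_k\in[0,1]^2$ and $|w_{k+1}-w_k|\le C/n$. Put

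$$\zeta_k=\frac{w_kD_k}{\sqrt n},\qquad U=\sum_{k=1}^n\zeta_k,\qquad\Gamma=\frac1n\sum_{k=1}^nw_kw_k^\top,\qquad\Delta=\sum_{k=1}^n\zeta_k\zeta_k^\top-\Gamma.$$

For $\theta\in\mathbb R^2$ let

$$m_3(\theta)=\frac1n\sum_{k=1}^n(\theta\cdot w_k)^3,\qquad Q_0(\theta)=\frac{\theta\cdot\Delta\theta}2-\frac{\mathrm i\,m_3(\theta)\,\mathbb ED_0^3}{3\sqrt n}.$$

**LEMMA 4.** *We have*

$$\Big\|\mathbb E_0\big[e^{\mathrm i\theta\cdot U}Q_0(\theta)\big]-\frac{\mathrm i\kappa\,m_3(\theta)}{6\sqrt n}\,\mathbb E_0e^{\mathrm i\theta\cdot U}\Big\|_1\le C(1+|\theta|)^Cn^{-1/2-c}.$$

PROOF. In this proof, implied constants grow at most polynomially in $|\theta|$. Put $t_k=\theta\cdot w_k$, $u=\theta\cdot U$ and

$$T=\sqrt n\,\theta\cdot\Delta\theta=n^{-1/2}\sum_kt_k^2(D_k^2-1).$$

Divide $\{1,\ldots,n\}$ into $b$ nearly equal intervals, where $b$ is a small power of $n$. Replace the contributions of the $l$th interval to $u$ and $T$ by their conditional expectations $u_l$ and $T_l$ given the innovations in that interval. The pairs $(u_l,T_l)$ are centered, independent, and independent of $\mathcal F_0$. Let $u'=\sum u_l$ and $T'=\sum T_l$. By Lemma 3,

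$$\|u_l\|_s+\|T_l\|_s=O(b^{-1/2}),\qquad\|u-u'\|+\|T-T'\|=O(b^an^{1/2-a})=O(n^{-c}).$$

Since $|e^{\mathrm ix}-1-\mathrm ix|\le C|x|^{s-1}$, we have $\mathbb ET_le^{\mathrm iu_l}=\mathrm i\,\mathbb ET_lu_l+O(b^{-s/2})$. Also $\mathbb Ee^{\mathrm i(u'-u_l)}=\mathbb Ee^{\mathrm iu'}+O(b^{-1/2})$. Multiplying and summing over $l$ gives

$$\mathbb ET'e^{\mathrm iu'}=\mathrm i\,\mathbb E(T'u')\,\mathbb Ee^{\mathrm iu'}+O(n^{-c}).$$

Hence $\|\mathbb E_0(Te^{\mathrm iu})-\mathrm i\,\mathbb E(Tu)\,\mathbb E_0e^{\mathrm iu}\|_1=O(n^{-c})$. Finally,

$$\mathbb E(Tu)=\frac1n\sum_{l\le k}t_lt_k^2\,\mathbb ED_lD_k^2=\beta\,m_3(\theta)+O(n^{-c}).$$

Here we used Lemma 3 for lags above $\sqrt n$, and $t_k-t_l=O(n^{-1/2})$ for the other lags. Since $\beta/2-\mathbb ED_0^3/3=\kappa/6$, the lemma follows. □

**LEMMA 5.** *We have $h_j=O(n^{-1})$. If $\kappa=0$, then $h_j=O(n^{-1-c})$. For each fixed $\theta$,*

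$$e^{-\theta\cdot\Gamma\theta/2}=\Big(1+\frac{\mathrm i\kappa\,m_3(\theta)}{6\sqrt n}\Big)\mathbb Ee^{\mathrm i\theta\cdot U}+O(n^{-1/2-c}).\tag{18}$$

PROOF. Let $n$ be large and $v=v_j/n\in[1/16,1/12]$. Let $N\sim N(0,vI)$ be independent, with density $\varphi_v$, and put $V=U+N$. Given $\mathcal F_0$, the vector $V$ has density $p(y)=\mathbb E_0\varphi_v(y-U)$. Let $\varphi$ be the density of $N(0,\Gamma+vI)$. By (9), $h_j=\mathbb E\int p\log(p/\varphi)$.

*Step 1: an exact identity.* Let $\eta=n^{-c_0}$ and

$$G=\Big\{\max_{k\le n}|D_k|\le\eta\sqrt n,\ |\Delta|\le\eta\Big\},$$

where $|\Delta|$ is the operator norm. Lemma 3 gives $\|\Delta\|_s\le Cn^{-1/2}$. So for a sufficiently small $c_0\in(0,1/4)$,

$$\mathbb P(G^c)\le C\eta^{-q}n^{1-q/2}+C\eta^{-s}n^{-s/2}\le Cn^{-1-c}.$$

With $\bar\zeta=\max_k|\zeta_k|$ we have $\mathbb E(\bar\zeta;\bar\zeta>1)\le Cn^{1-q/2}$. Hence also $\mathbb E(1+\bar\zeta;G^c)\le Cn^{-1-c}$.

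Let $\tau$ be the first $k$ at which the matrix inequality $\sum_{l\le k}\zeta_l\zeta_l^\top\le\Gamma+\eta I$ fails, or $n$ if there is none. Then $\tau=n$ on $G$. Using the product of McLeish [20], set

$$F(\theta)=e^{-\theta\cdot(\Gamma+vI)\theta/2}\prod_{k\le\tau}(1+\mathrm i\theta\cdot\zeta_k).$$

Since $|1+\mathrm ix|\le e^{x^2/2}$, we have $|F(\theta)|\le(1+|\theta|\bar\zeta)e^{-v|\theta|^2/4}$. The stopped product is a martingale, so $\mathbb E_0F$ is the Fourier transform of $\varphi$.

*Step 2: expansion on $G$.* Taking logarithms on $G$, we get

$$F(\theta)=\exp\{\mathrm i\theta\cdot U-v\,\theta\cdot\theta/2+\Phi(\theta)\},$$

$$\Phi(\theta)=\frac{\theta\cdot\Delta\theta}2-\frac{\mathrm i}3\sum_k(\theta\cdot\zeta_k)^3-\sum_{r\ge4}\frac1r\sum_k(-\mathrm i\theta\cdot\zeta_k)^r.$$

On $G$ we have $\bar\zeta\le2\eta$ and $\sum|\zeta_k|^2\le C$. So $\Phi$ is analytic and bounded by $C$ on the complex ball $|\theta|\le\eta^{-1/3}$. Fix $K$ with $\eta^{K/3}\le n^{-2}$, and let $1+Q$ be the Taylor polynomial of $e^\Phi$ of degree $K$. Use Cauchy's estimates for $|\theta|\le\eta^{-1/3}/2$ and the Gaussian bound on $F$ elsewhere. This gives, on $G$,

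$$\big|F(\theta)-e^{\mathrm i\theta\cdot U-v|\theta|^2/2}[1+Q(\theta)]\big|\le Cn^{-2}e^{-v|\theta|^2/8},\qquad\theta\in\mathbb R^2.\tag{19}$$

Write $|Q|$ for the largest modulus of a coefficient of a polynomial. Clearly $\||Q_0|\|_s\le Cn^{-1/2}$. We claim that

$$\big\|\mathbf 1_G|Q-Q_0|\big\|_s\le Cn^{-1/2-c}.$$

Let $\chi(x)$ be $x/\sqrt n$ clipped to $[-\eta,\eta]$. On $G$,

$$(\theta\cdot\zeta_k)^3=(\theta\cdot w_k)^3D_k^2\chi(D_k)/n,\qquad|\zeta_k|^4\le4D_k^2\chi(D_k)^2/n.$$

Lemma 3 applies to $x^2\chi(x)$ and $x^2\chi(x)^2$ with $\lambda=4\eta$. The means of these functions of $D_0$ are $\mathbb ED_0^3/\sqrt n+O(1/(\eta n))$ and $O(1/n)$. So, on $G$, the coefficients of $\Phi-Q_0$ up to degree $K$ are $O(n^{-1/2-c})$ in $L^s$. The coefficients of $\Phi$ are at most $C\eta$ on $G$, so the powers $\Phi^2,\Phi^3,\ldots$ contribute $O(\eta n^{-1/2})$ in $L^s$. This proves the claim.

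Taking expectations of $F(\theta)$, and using (19), the claim and Lemma 4, we obtain (18).

*Step 3: densities.* For a polynomial $P$, define the polynomial $\tilde P$ by requiring that $\tilde P\varphi_v$ have Fourier transform $P(\theta)e^{-v|\theta|^2/2}$. Fourier inversion, Step 1 and (19) give

$$\varphi-p=p\,m+r,\qquad\mathbb E\sup_y|r(y)|\le Cn^{-1-c},$$

where $p(y)m(y)=\mathbb E_0[\mathbf 1_G\tilde Q(y-U)\varphi_v(y-U)]$. By Bayes' formula,

$$m(V)=\mathbb E[\mathbf 1_G\tilde Q(N)\,|\,\mathcal F_0,V],$$

so that $\|m(V)\|_s\le Cn^{-1/2}$. We use the elementary inequalities

$$p\log\frac p\varphi-p+\varphi\le C\Big(1+\log^+\frac p\varphi\Big)\frac{(p-\varphi)^2}{p+\varphi},\qquad\frac{(p-\varphi)^2}{p+\varphi}\le p|m|^2+2|r|.$$

Here $\log^+(p/\varphi)\le C(1+|y|^2)$, because $p\le C$. Let $R=(\log n)^4$. Outside the ball of radius $R$, bound $(p-\varphi)^2/(p+\varphi)$ by $p+\varphi$. We obtain

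$$h_j\le C\,\mathbb E\big[(1+|V|^2)|m(V)|^2;|V|\le R\big]+C\,\mathbb E\big[1+|V|^2;|V|>R\big]+Cn^{-1-c}.$$

*Step 4: tails.* By Bercu and Touati ([3], Theorem 2.1), a square integrable martingale $M$ satisfies

$$\mathbb P\big(|M_n|\ge x,\ [M]_n+\langle M\rangle_n\le y\big)\le2e^{-x^2/(2y)}.$$

For each coordinate of $U$, the sum of the two brackets is at most $n^{-1}\sum_k[D_k^2+\mathbb E(D_k^2|\mathcal F_{k-1})]$. By Lemma 3 and Burkholder's inequality, this differs from $2$ by $O(n^{-1/2})$ in $L^s$. Taking $y=x^{3/2}$ yields

$$\mathbb P(|V|>x)\le Ce^{-c\sqrt x}+Cn^{-s/2}x^{-3s/2},\qquad x\ge3.$$

So the second term in the bound for $h_j$ is $O(n^{-1-c})$. Also every moment of $|V|\mathbf 1_{|V|\le R}$ is bounded in $n$. Since $s>2$, Hölder's inequality bounds the first term by $C\|m(V)\|_s^2$. Hence $h_j=O(1/n)$.

*Step 5: the case $\kappa=0$.* Replacing $\mathbf 1_GQ$ by $Q_0$ changes $m(V)$ by $O(n^{-1/2-c})$ in $L^1$. Fourier inversion and Lemma 4 therefore give

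$$\mathbb E\big[|m(V)|;|V|\le R\big]\le Cn^{-1/2-c}+CR^2\int e^{-v|\theta|^2/2}\big\|\mathbb E_0[e^{\mathrm i\theta\cdot U}Q_0(\theta)]\big\|_1\,d\theta\le CR^2n^{-1/2-c}.$$

Interpolating with the $L^s$ bound, and decreasing $c$, we get $\|m(V)\mathbf 1_{|V|\le R}\|\le Cn^{-1/2-c}$. Since $R$ is a power of $\log n$, it follows that $h_j=O(n^{-1-c})$. □

**PROOF OF THEOREM 3.** Let $M_n=\sum_{k\le n}D_k$. By Lemma 3,

$$\mathbb EM_n^3=n\,\mathbb ED_0^3+3\sum_{1\le l<k\le n}\mathbb ED_lD_k^2=n\kappa+o(n).$$

By (17), $\mathbb ES_n^3=\mathbb EM_n^3+3\mathbb EM_n^2(\rho_0-\rho_n)+O(\sqrt n)$. Here $\mathbb EM_n^2\rho_0=\mathbb E\rho_0\sum_k(D_k^2-1)=O(\sqrt n)$. To treat $\rho_n$, approximate it in $L^2$ by a centered function of $\varepsilon_{n-m+1},\ldots,\varepsilon_n$, which is independent of $M_{n-m}$. This shows that $\mathbb EM_n^2\rho_n=o(n)$. Hence $\mathbb ES_n^3/n\to\kappa$.

A Gaussian decomposition of $(D_k)$ can be joined with $(\xi_k)$, conditionally independently given $(D_k)$. This preserves stationarity. By (17) it yields a decomposition of $(X_k)$, in which $\psi_k$ is changed by $\rho_k\in L^q$. The same argument works in the other direction. So it suffices to treat $X_k=D_k$.

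Assertion (i) follows from Lemma 5 and Proposition 1(ii) with $r=2$ and $\alpha=1$. Lemma 5 and Proposition 1(iii) show that (a) implies (b). Clearly (b) implies (c).

Assume (c). By Lemma 1 there is a decomposition with $\psi_0\in L^1$. Let $A_k'$ be the averages in (3) formed from $\sigma\mathbb B$. By (2), the variable $(A_2-A_1)-(A_2'-A_1')$ is the difference of the averages of $\psi_t$ over the odd $t$ in $(L,2L)$ and in $(0,L)$. By the mean ergodic theorem the two averages have the same limit in $L^1$. So for any decomposition with integrable $\psi_0$,

$$\|(A_2-A_1)-(A_2'-A_1')\|_1\to0\qquad\text{as }L\to\infty.\tag{20}$$

Take $\theta=(-1,1)$, so that $\theta\cdot U=(A_2-A_1)/\sqrt n$. By (20),

$$\mathbb Ee^{\mathrm i\theta\cdot U}=e^{-\theta\cdot\Gamma\theta/2}+o(n^{-1/2}).$$

The weights $\theta\cdot w_k$ form a tent of height one, so $m_3(\theta)\to1/4$ and $\theta\cdot\Gamma\theta\le1$. Comparison with (18) gives $\kappa=0$. □

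## REFERENCES

[1] AARONSON, J. and DENKER, M. (2001). Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps. *Stoch. Dyn.* **1** 193–237.

[2] BÁRTFAI, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Sci. Math. Hungar.* **1** 161–168.

[3] BERCU, B. and TOUATI, A. (2008). Exponential inequalities for self-normalized martingales with applications. *Ann. Appl. Probab.* **18** 1848–1869.

[4] BERKES, I., LIU, W. and WU, W. B. (2014). Komlós–Major–Tusnády approximation under dependence. *Ann. Probab.* **42** 794–817.

[5] BIRCH, J. J. (1962). Approximations for the entropy for functions of Markov chains. *Ann. Math. Statist.* **33** 930–938.

[6] CUNY, C., DEDECKER, J., KOREPANOV, A. and MERLEVÈDE, F. (2020). Rates in almost sure invariance principle for quickly mixing dynamical systems. *Stoch. Dyn.* **20**. arXiv:1811.09094.

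[7] DARLING, D. A. and KAC, M. (1957). On occupation times for Markoff processes. *Trans. Amer. Math. Soc.* **84** 444–458.

[8] DEDECKER, J. and MERLEVÈDE, F. (2002). Necessary and sufficient conditions for the conditional central limit theorem. *Ann. Probab.* **30** 1044–1081.

[9] GORDIN, M. I. (1969). The central limit theorem for stationary processes. *Dokl. Akad. Nauk SSSR* **188** 739–741. See also [10].

[10] GORDIN, M. I. and LIFŠIC, B. A. (1978). The central limit theorem for stationary Markov processes. *Soviet Math. Dokl.* **19** 392–394.

[11] HALL, P. and HEYDE, C. C. (1980). *Martingale Limit Theory and Its Application.* Academic Press, New York.

[12] HARRIS, T. E. and ROBBINS, H. (1953). Ergodic theory of Markov chains admitting an infinite invariant measure. *Proc. Natl. Acad. Sci. USA* **39** 860–864.

[13] HOLROYD, A. E., PEMANTLE, R., PERES, Y. and SCHRAMM, O. (2009). Poisson matching. *Ann. Inst. H. Poincaré Probab. Statist.* **45** 266–287.

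[14] JIRAK, M. (2023). A Berry–Esseen bound with (almost) sharp dependence conditions. *Bernoulli* **29** 1219–1245.

[15] KOMLÓS, J., MAJOR, P. and TUSNÁDY, G. (1975, 1976). An approximation of partial sums of independent RV's and the sample DF. I, II. *Z. Wahrsch. Verw. Gebiete* **32** 111–131; **34** 33–58.

[16] KOSLOFF, Z. and VOLNÝ, D. (2026). Strong invariance principles in deterministic systems. arXiv:2610.22073.

[17] KRENGEL, U. (1985). *Ergodic Theorems.* de Gruyter, Berlin.

[18] LIU, W. and LIN, Z. (2009). Strong approximation for a class of stationary processes. *Stochastic Process. Appl.* **119** 249–280.

[19] MARTON, K. (1986). A simple proof of the blowing-up lemma. *IEEE Trans. Inform. Theory* **32** 445–446.

[20] MCLEISH, D. L. (1974). Dependent central limit theorems and invariance principles. *Ann. Probab.* **2** 620–628.

[21] MERLEVÈDE, F. and RIO, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. *Electron. J. Probab.* **20**, no. 14.

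[22] RIO, E. (2009). Upper bounds for minimal distances in the central limit theorem. *Ann. Inst. H. Poincaré Probab. Statist.* **45** 802–817.

[23] RUDOLPH, D. J. (1988). Asymptotically Brownian skew products give non-loosely Bernoulli K-automorphisms. *Invent. Math.* **91** 105–128.

[24] SCHMIDT, K. (1977). *Cocycles on Ergodic Transformation Groups.* Macmillan, Delhi.

[25] STRASSEN, V. (1964). An invariance principle for the law of the iterated logarithm. *Z. Wahrsch. Verw. Gebiete* **3** 211–226.

[26] TALAGRAND, M. (1996). Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* **6** 587–600.

[27] WU, W. B. (2005). Nonlinear system theory: Another look at dependence. *Proc. Natl. Acad. Sci. USA* **102** 14150–14154.

[28] WU, W. B. (2007). Strong invariance principles for dependent random variables. *Ann. Probab.* **35** 2294–2320.

[29] ZHANG, Y. and XIE, Q. (2026). Wasserstein-p central limit theorem rates: From local dependence to Markov chains. arXiv:2601.08184.
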